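\documentclass[12pt]{amsart}

\usepackage{amssymb, amsfonts, amsmath, amsthm, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Local extrema of Hecke--Maass forms]
{The number of local extrema of a Hecke--Maass form \\ on a compact arithmetic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that a Hecke--Maass form of eigenvalue $\frac14+t^2$, on the compact hyperbolic surface attached to an Eichler order over $\mathbb{Q}$, has at least $t^{2-o(1)}$ strict local extrema. The exponent is the one predicted by the random wave model. The proof combines a conservation law for eigenfunctions with an estimate showing that the microlocal lift of the form cannot concentrate on any set of polynomially small measure.
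\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal{O}$ be an Eichler order of reduced discriminant $D$ in an indefinite quaternion division algebra over $\mathbb{Q}$, and let $\Gamma\subset G=\mathrm{PSL}_2(\R)$ be the image of its group of units of norm one. The surface $\Gamma\backslash\mathbb{H}$ is compact. A Hecke--Maass form is a non-zero real function $\varphi$ on this surface which satisfies
$$\Delta\varphi+(\tfrac14+t^2)\varphi=0$$
and is an eigenfunction of the Hecke operators $T_p$ for $p\nmid D$. We study the number of strict local maxima and minima of $\varphi$ as $t\to\infty$. Since $\varphi$ oscillates on the scale $1/t$, we write $\mathcal{N}(\varphi)$ for the largest size of a set of strict local extrema whose mutual distances are at least $1/t$. Our main result determines the rate of growth of this quantity.

\begin{theorem}\label{main}
Let $\varepsilon>0$. Every Hecke--Maass form on $\Gamma\backslash\mathbb{H}$ with $t$ sufficiently large satisfies
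$$ t^{2-\varepsilon}\ll \mathcal{N}(\varphi)\ll t^2, $$
where the implied constants depend only on $\Gamma$ and $\varepsilon$. In particular, $\varphi$ has $\gg t^{2-\varepsilon}$ isolated critical points.
\end{theorem}

The upper bound is a comparison of areas, so the content of the theorem is the lower bound.

Yau \cite{Y} asked whether the number of critical points of an eigenfunction grows with the eigenvalue. On a general surface it need not: Jakobson and Nadirashvili \cite{JN} found a sequence of eigenfunctions on a torus with a bounded number of critical points. In negative curvature, Berry's random wave model \cite{B} predicts the order $t^2$. This is the order of the expected number of extrema of a random spherical harmonic of degree $t$; see \cite{CMW}.

For Hecke--Maass forms, the closest earlier results that we know concern nodal domains, each of which contains an extremum. Jang and Jung \cite{JJ} showed that their number tends to infinity for arithmetic triangle groups. Assuming the Lindel\"of hypothesis, Ghosh, Reznikov, and Sarnak \cite{GRS1,GRS2} bounded it below by a small power of $t$, on the modular surface and on certain compact surfaces with a reflection. Theorem \ref{main} needs neither a symmetry nor an unproved hypothesis, but it says nothing about nodal domains.

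We expect that $\mathcal{N}(\varphi)\asymp t^2$, and that the same is true without the separation condition. Our method does not remove the $\varepsilon$, and it gives no upper bound for extrema that cluster within a wavelength.

\section{Initial Reductions}

Give $X=\Gamma\backslash G$ its invariant probability measure. We write $|E|$ for the measure of $E\subset X$ and $\|\cdot\|$ for the norm of $L^2(X)$, and we assume that $\|\varphi\|=1$. Implied constants may depend on $\Gamma$ and on fixed exponents and cutoff functions. Integrals over the circle have total mass one, $e_\theta=(\cos\theta,\sin\theta)$, and $B_r\subset\R^2$ is the disc of radius $r$ about the origin.

The group $G$ acts on $L^2(X)$ by right translation. Let $H,U,V$ be the usual basis of its Lie algebra, with
$$[H,U]=U,\qquad [H,V]=-V,\qquad [U,V]=2H.$$
Thus $H$ generates the geodesic flow. Put $\Theta=\frac12(U-V)$, $k_\theta=\exp(\theta\Theta)$, and
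$$H_\theta=\mathrm{Ad}(k_\theta)H=\cos\theta\, H-\tfrac12\sin\theta\,(U+V).$$
The principal series representation generated by $\varphi=\varphi_0$ has an orthonormal basis $(\varphi_m)_{m\in\mathbb{Z}}$ such that $\varphi_m(xk_\theta)=e^{im\theta}\varphi_m(x)$ and
\begin{equation}\label{ladder}
H_\theta\varphi_m=\tfrac12(\tfrac12+it+m)e^{i\theta}\varphi_{m+1}+\tfrac12(\tfrac12+it-m)e^{-i\theta}\varphi_{m-1}.
\end{equation}
Fix a smooth, compactly supported $\chi:\R\to[0,1]$ equal to $1$ on $[-1,1]$. Set $M=\sqrt t$ and
$$\Psi=M^{-1/2}\sum_m\chi(m/M)\varphi_m,\qquad \beta_x(\theta)=M^{1/2}\Psi(xk_\theta).$$
The function $\Psi$ is a smoothed form of the microlocal lift used by Wolpert \cite{W} and Lindenstrauss \cite{L}.

We may assume that $\varepsilon\le 1/100$, and we put $K=t^\varepsilon$. For $x\in X$ and $y=re_\vartheta\in\R^2$, define
$$u_x(y)=\varphi\big(x\exp(rH_\vartheta/t)\big),\qquad v_x(y)=\int\beta_x(\theta)e^{iy\cdot e_\theta}\,d\theta.$$
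Then $u_x$ is $\varphi$ in rescaled normal coordinates, while $v_x$ solves the Euclidean equation $\Delta v+v=0$. Let $v_x^\flat$ be defined like $v_x$, but with the density $\sum_{|m|\le10K}\varphi_m(x)e^{im\theta}$. We claim that
\begin{equation}\label{approx}
\int_X\Big(\|u_x-v_x\|^2_{C^1(B_{4K})}+\|u_x-v^\flat_x\|^2_{C^1(B_{4K})}\Big)dx\ll K^4/t.
\end{equation}
Indeed, let $S\varphi_m=\frac i2(e^{i\vartheta}\varphi_{m+1}+e^{-i\vartheta}\varphi_{m-1})$. By \eqref{ladder}, $\|(H_\vartheta/t-S)f\|\ll(\|f\|+\|\Theta f\|)/t$. Also
$$e^{rS}\varphi=\sum_m i^mJ_m(r)e^{im\vartheta}\varphi_m\qquad\text{and}\qquad\|\Theta e^{rS}\varphi\|\le r.$$
For $r\le4K$, the terms with $|m|>10K$ are exponentially small. Duhamel's formula therefore shows that, at each $y\in B_{4K}$, both differences in \eqref{approx} are $O(K^2/t)$ in $L^2(X)$. Their $y$-derivatives of order at most six are $O(1)$ in $L^2(X)$. Interpolation between $L^2(B_{4K})$ and $H^6(B_{4K})$, followed by the embedding $H^3\subset C^1$, gives \eqref{approx}.

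For a function $v$ on a disc about the origin, define
$$Q(v)=\big(|v|^2+|\nabla v|^2\big)I-2\Re(\nabla v\otimes\nabla\bar v),\qquad \Phi_v(y)=\int_0^1Q(v)(\tau y)\,y\,d\tau.$$
For unit vectors $e\neq e'$, the matrix $(1+e\cdot e')I-e\otimes e'-e'\otimes e$ is twice the orthogonal projection $\Pi_\zeta$ onto the line spanned by $\zeta=e-e'$. Hence, if $v(y)=\int\beta(\theta)e^{iy\cdot e_\theta}d\theta$, then
\begin{equation}\label{symbol}
Q(v)(y)=2\iint\beta(\theta)\overline{\beta(\theta')}\,\Pi_\zeta\, e^{iy\cdot\zeta}\,d\theta\,d\theta',\qquad \zeta=e_\theta-e_{\theta'}.
\end{equation}
Since $|\Pi_\zeta y|=|y\cdot\zeta|/|\zeta|$, the quadratic form $\Phi_v(y)$ has a kernel of size $O(\min(|y|,|\zeta|^{-1}))$. Schur's test gives
\begin{equation}\label{schur}
|\Phi_v(y)|\ll\log K\int|\beta|^2\,d\theta\qquad(y\in B_{4K}).
\end{equation}

\section{Auxiliary Theorems and the Proof of Theorem \ref{main}}

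We deduce Theorem \ref{main} from three results. The first contains all of the arithmetic, and it is used only to prove the second.

Normalize the Hecke operators so that $T_{p^2}=T_p^2-1$. Both $T_p$ and $T_{p^2}$ are self-adjoint, preserve positivity, and commute with $G$. Call a function $g\ge0$ on $X$ \emph{subinvariant} if
$$g\le(T_p+T_{p^2})g\qquad\text{for every prime }p\nmid D.$$
The modulus of any Hecke eigenfunction is subinvariant, because $|\lambda|+|\lambda^2-1|\ge1$ for real $\lambda$. Let $\mathcal{G}(\Lambda)$ be the set of subinvariant $g\in H^1(X)$ with
$$\|g\|,\ \|Hg\|\le1\qquad\text{and}\qquad\|Ug\|,\ \|Vg\|\le\Lambda.$$

\begin{theorem}\label{spread}
For every $\eta>0$ there is a $\kappa>0$ such that $\|g\one_E\|\ll\Lambda^{-\kappa}$ whenever $\Lambda\ge1$, $g\in\mathcal{G}(\Lambda)$, and $|E|\le\Lambda^{-\eta}$.
\end{theorem}

The second result says that, after a small piece is removed, the fourth moments of $\beta_x$ are not much larger than those of white noise on the circle.

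\begin{theorem}\label{split}
For every $0<\eta\le1/100$ there are a $\kappa>0$, independent of $\varphi$, and a decomposition $\beta_x=\beta_x'+\beta_x''$ such that, for all bounded measurable functions $q$ and $b$,
\begin{equation}\label{light}
\Big\|\iint\beta'_x(\theta)\overline{\beta'_x(\theta')}\,q(\theta,\theta')\,d\theta\,d\theta'\Big\|^2\ll t^{7\eta}\bigg\{\iint|q|^2+\sup_{|h|\le t^{-1/3}}\Big(\int|q(\theta,\theta+h)|\,d\theta\Big)^2\bigg\}
\end{equation}
and
\begin{equation}\label{heavy}
\Big\|\int\beta''_x(\theta)b(\theta)\,d\theta\Big\|^2\ll t^{-\kappa}\int|b|^2.
\end{equation}
\end{theorem}

The third result holds for every Laplace eigenfunction.

\begin{theorem}\label{ridge}
Suppose that $u=u_x$ has no strict local extremum in $B_{4K}$. Then for each $p\in B_{2K}$ there is a point $p'$ with $|p'-p|\le K$ and
$$Ku(p)^2\le|\Phi_u(p')-\Phi_u(p)|+O\Big(\|u\|^2_{C^1(p+B_K)}+t^{-1}\|u\|^2_{C^1(B_{4K})}\Big).$$
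\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a real $w\in C_c^\infty(B_{1/4})$ with $\int w^2=1$. Put
$$w_K(y)=K^{-1}w(y/K),\qquad\langle f\rangle=\int fw_K^2\,dy,\qquad\Sigma_x=\langle Q(v_x)\rangle.$$

We first show that $\Phi_{v_x}$ is usually close to a linear map. Fix $y\in B_{4K}$. By \eqref{symbol}, the quadratic form $\Phi_v(y)-\langle Q(v)\rangle y$ has a kernel $q$ with
$$|q|\ll\min\big(K^2|\zeta|,|\zeta|^{-1}\big).$$
For this kernel, the expression in braces in \eqref{light} is $O(K)$. Take $\eta=\varepsilon/14$ in Theorem \ref{split}, and write $v_x=v_x'+v_x''$ accordingly. The value of the form at $v_x'$ is then $O(K^{3/4})$ in $L^2(X)$. At each point of the plane, $v_x$ and $\nabla v_x$ are $O(1)$ in $L^2(X)$. By \eqref{heavy} and the Cauchy--Schwarz inequality, $Q(v_x)-Q(v_x')$ is therefore $O(t^{-\kappa/2})$ in $L^1(X)$. Thus, for some fixed $0<\gamma\le\varepsilon/4$,
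\begin{equation}\label{linear}
\int_X|\Phi_{v_x}(y)-\Sigma_xy|\,dx\ll Kt^{-\gamma}.
\end{equation}

Set $Z=t^{\gamma/10}$. Call $x$ \emph{good} if both $C^1$ norms in \eqref{approx} are at most $t^{-1/3}$ and
\begin{equation}\label{good}
\sum_{|m|\le10K}|\varphi_m(x)|^2\le KZ,\qquad\int_{B_{4K}}|\Phi_{v_x}(y)-\Sigma_xy|\,dy\le K^3Z^{-9}.
\end{equation}
By \eqref{approx}, \eqref{linear}, and Markov's inequality, the points that are not good have measure $O(1/Z)$.

Now fix a good $x$ for which $u_x$ has no strict local extremum in $B_{4K}$, and drop the subscript $x$. We show that $v$ is nearly constant in some direction. By \eqref{good}, we have $|v^\flat|^2+|\nabla v^\flat|^2\ll KZ$ in the whole plane. Consequently $\Phi_u$, $\Phi_v$, and $\Phi_{v^\flat}$ differ by $O(1)$ on $B_{4K}$, and by \eqref{schur} they are $O(KZ\log K)$. Theorem \ref{ridge} gives $u^2\ll Z\log K$ on $B_{2K}$. Using the interior gradient estimate for $v$, we obtain
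\begin{equation}\label{sup}
|u|+|\nabla u|+|v|+|\nabla v|\ll Z\qquad\text{on }B_{2K-1}.
\end{equation}
Hence $\Phi_v(y)-\Sigma y$ has Lipschitz constant $O(Z^2)$ on this disc. If it has size $dK$ at a point of $B_{7K/4}$, then it has size at least $dK/2$ on a disc of radius $\gg dK/Z^2$. By \eqref{good} this forces $d^3Z^{-4}\ll Z^{-9}$, so $d\ll1/Z$. A second application of Theorem \ref{ridge}, now with \eqref{sup}, yields
\begin{equation}\label{top}
u^2\le\|\Sigma\|_{\mathrm{op}}+O(1/Z)\qquad\text{on }B_{K/2}.
\end{equation}

We next use the inequality of Duffin and Schaeffer \cite{DS}, applied on lines. It states that a bounded real function $f$ with spectrum in $\overline{B_\sigma}$ satisfies $|\nabla f|^2+\sigma^2f^2\le\sigma^2\sup f^2$. Let $\chi_0$ be a real Schwartz function with spectrum in $B_1$ and $|\chi_0|\le\chi_0(0)=1$. For $p\in B_{K/4}$, take
$$f(y)=\chi_0\big((y-p)/\sqrt K\big)\,\Re v^\flat(y),\qquad\sigma=1+K^{-1/2}.$$
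This function is $O(1/K)$ outside $B_{K/2}$, so $f^2$ obeys the bound \eqref{top} everywhere. Evaluating the inequality at $p$ and averaging over $p$, we find that
\begin{equation}\label{bern}
a:=\big\langle|v|^2+|\nabla v|^2\big\rangle\le\|\Sigma\|_{\mathrm{op}}+O(1/Z).
\end{equation}
Let $0\le n_1\le n_2$ be the eigenvalues of $\langle\Re(\nabla v\otimes\nabla\bar v)\rangle$. Since $\Delta|v|^2=2|\nabla v|^2-2|v|^2$, integration by parts gives $a=2n_1+2n_2+O(Z^2/K^2)$. The eigenvalues of $\Sigma$ are $a-2n_1$ and $a-2n_2$, so $\|\Sigma\|_{\mathrm{op}}=2n_2+O(Z^2/K^2)$. By \eqref{bern}, $n_1\ll1/Z$. Together with \eqref{sup}, this provides a unit vector $e(x)$, which we may choose measurably, such that
\begin{equation}\label{flat}
\int_{\R^2}\big|e(x)\cdot\nabla(w_Kv_x)\big|^2dy\ll1/Z.
\end{equation}

Finally, we show that \eqref{flat} cannot hold for too many $x$. Let $F(x,\xi)$ be the unitary Fourier transform of $w_Kv_x$. Then
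$$F(x,\xi)=\int\beta_x(\theta)b_\xi(\theta)\,d\theta,\qquad b_\xi(\theta)=K\hat w\big(K(\xi-e_\theta)\big),$$
and $\iint|F|^2\,dx\,d\xi=1+o(1)$ by \eqref{approx}. The function $m(\xi)=\int|b_\xi|^2d\theta$ is a probability density. Let $\nu$ be the measure $m(\xi)\,dx\,d\xi$. For any $\eta$, Theorem \ref{split} with $q=b_\xi\otimes\overline{b_\xi}$ gives $F=F'+F''$, where
$$\int_X|F'(x,\xi)|^4dx\ll t^{7\eta}m(\xi)^2,\qquad\int_X|F''(x,\xi)|^2dx\ll t^{-\kappa}m(\xi).$$
It follows that, for every $\mathcal{S}\subset X\times\R^2$,
\begin{equation}\label{phase}
\iint_{\mathcal{S}}|F|^2\,dx\,d\xi\ll t^{7\eta/2}\nu(\mathcal{S})^{1/2}+t^{-\kappa}.
\end{equation}

Let $E$ be the set of $x$ for which $u_x$ has a strict local extremum in $B_{4K}$, and suppose that $|E|\le t^{-\varepsilon}$. Let $\mathcal{S}$ consist of the pairs $(x,\xi)$ for which $x\in E$, or $x$ is not good, or $|\xi\cdot e(x)|\le Z^{-1/4}$. The density $m$ gives mass $O(\alpha+1/K)$ to any strip $|\xi\cdot e|\le\alpha$, so $\nu(\mathcal{S})\ll Z^{-1/4}$. With $\eta=\gamma/1000$, the right-hand side of \eqref{phase} is $o(1)$. By \eqref{flat} and Plancherel's theorem, the integral of $|F|^2$ over the complement of $\mathcal{S}$ is $O(Z^{-1/2})$. This is a contradiction for large $t$.

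Therefore $|E|>t^{-\varepsilon}$. Every point of $E$ lies above a point within distance $(4K+1)/t$ of a maximal $1/t$-separated set of strict local extrema. Hence $\mathcal{N}(\varphi)K^2/t^2\gg t^{-\varepsilon}$, that is, $\mathcal{N}(\varphi)\gg t^{2-3\varepsilon}$. Since $\varepsilon$ is arbitrary, the lower bound follows. Strict local extrema are isolated critical points, by the normal form at the start of \S\ref{sec:ridge}.
\end{proof}

\noindent{\sc Remarks.}
\begin{enumerate}
\item The use of Hecke operators to rule out concentration goes back to Rudnick and Sarnak \cite{RS} and to Bourgain and Lindenstrauss \cite{BL}, who considered geodesics and tubes. In Theorem \ref{spread} the set $E$ is arbitrary. Combining $T_p$ with $T_{p^2}$ is familiar from amplification, as in \cite{IS}.
\item The proof of Theorem \ref{split} adapts Fefferman's $L^4$ argument for the circle \cite{F}. The matrix $Q$ is the cofactor matrix of the stress-energy tensor, whose conservation underlies identities such as those in \cite{G}.
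\end{enumerate}

\section{Lemmas}

The orthogonal complement of the constants in $L^2(X)$ is a direct sum of irreducible representations $\pi$ of $G$, on each of which $T_p$ acts by a real scalar $\lambda_\pi(p)$. The Casimir operator $H^2+\frac12(UV+VU)$ acts on $\pi$ by a real scalar $-\omega_\pi$. We put $\mu_\pi=\max(1,|\omega_\pi|^{1/2})$. In this section and the next, $\epsilon>0$ is arbitrarily small and is unrelated to $\varepsilon$.

\begin{lemma}\label{sieve}
There is an absolute constant $C$ with the following property. Let $n\in\{2,3\}$, $\mathcal{Q}\geq 2$, and $N\ge\mathcal{Q}^C$. Then, for any complex numbers $c(m)$,
$$\sum_{\Pi}\Big|\sum_{\substack{m\le N\\(m,q_\Pi)=1}}c(m)\lambda_\Pi(m)\Big|^2\ll N^{1+\epsilon}\sum_{m\le N}|c(m)|^2.$$
Here $\Pi$ runs over the cuspidal automorphic representations of $\mathrm{GL}_n$ over $\mathbb{Q}$ with trivial central character and analytic conductor at most $\mathcal{Q}$, and $q_\Pi$ is the arithmetic conductor.
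\end{lemma}

\begin{proof}
This follows from the large sieve inequality of Thorner and Zaman \cite{TZ}, since the number of such $\Pi$ is $\mathcal{Q}^{O(1)}$ by \cite{BTZ}.
\end{proof}

The next lemma uses Linnik's device of taking a high power, as in the work of Duke and Kowalski \cite{DK}.

\begin{lemma}\label{few}
Fix $0<\alpha<1$, and let $\Lambda$ be large. Let $\mathcal{P}$ be the set of primes in $(\Lambda^\alpha,2\Lambda^\alpha]$, and let $a_\pi$ be the eigenvalue on $\pi$ of
$$A=\frac1{\#\mathcal{P}}\sum_{p\in\mathcal{P}}(T_p+T_{p^2}).$$
There is an integer $k=k(\alpha)\geq 1$ such that $\sum_{\mu_\pi\le\Lambda^2}|a_\pi|^{2k}\ll\Lambda^\epsilon$.
\end{lemma}

\begin{proof}
The Jacquet--Langlands correspondence \cite{JL} attaches to $\pi$ a cuspidal representation $\Pi_2$ of $\mathrm{GL}_2$ with trivial central character, conductor dividing $D$, and $\lambda_{\Pi_2}(p)=\lambda_\pi(p)$. At a prime where the algebra ramifies, $\Pi_2$ is a twist of the Steinberg representation. It is therefore not dihedral, and its symmetric square $\Pi_3$ is cuspidal \cite{GJ}, with $\lambda_{\Pi_3}(p)=\lambda_\pi(p)^2-1$. Both analytic conductors are $\Lambda^{O(1)}$. Each of $\Pi_2$ and $\Pi_3$ arises from $O(1)$ choices of $\pi$. This follows from multiplicity one and from Ramakrishnan's theorem, in the appendix to \cite{DK}, that $\Pi_3$ determines $\Pi_2$ up to a twist; here the twist must be quadratic and unramified outside $D$.

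For $\Pi=\Pi_n$, the coefficient $\lambda_\Pi(p^j)$ is a monic polynomial of degree $j$ in $\lambda_\Pi(p)$, and this polynomial depends only on $j$ and $n$. Thus
$$\Big(\sum_{p\in\mathcal{P}}\lambda_\Pi(p)\Big)^k=\sum_{m\le(2\Lambda^\alpha)^k}c(m)\lambda_\Pi(m),$$
with $c(m)$ independent of $\pi$. A $k$-tuple of primes contributes to $c(m)$ only if it contains every prime dividing $m$, and each of its other primes at least twice. If $m$ has $r$ distinct prime factors, then $c(m)\ll(\#\mathcal{P})^{(k-r)/2}$. Hence $\sum|c(m)|^2\ll(\#\mathcal{P})^k$. For $k$ large in terms of $\alpha$, Lemma \ref{sieve} applies with $N=(2\Lambda^\alpha)^k$. We divide by $(\#\mathcal{P})^{2k}$ and add the estimates for $n=2$ and $n=3$.
\end{proof}

\begin{lemma}\label{ciw}
Let $d\varsigma$ be arc length on a fixed compact, smooth, strictly convex plane arc of non-vanishing curvature. For $R\ge1$ and any weight $W\ge0$,
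$$\int_{B_R}|\widehat{f\,d\varsigma}|^2\,W\ll R^\epsilon\sup_{\mathcal{T}}\Big(\int_{\mathcal{T}}W^{3/2}\Big)^{2/3}\int|f|^2d\varsigma,$$
where $\mathcal{T}$ runs over the rectangles of dimensions $R^{1/2}\times R$.
\end{lemma}

\begin{proof}
This is the planar case of the main inequality of Carbery, Iliopoulou, and Wang \cite{CIW}.
\end{proof}

The Kirillov model realizes $\pi$ on $L^2(dz/|z|)$, over $\R^\times$ or over a half-line. Functions in $C_c^\infty$ are smooth vectors, and
$$U=iz,\qquad H=z\frac{d}{dz},\qquad V=\frac iz\,(\omega_\pi+H^2-H).$$
Call $\psi\in\pi$ \emph{balanced} if it corresponds to $b(z/\mu_\pi)$, where $b$ is smooth, is supported in $\frac12\le|z|\le8$, and has $\|b\|_{C^2}\le1$. Then $\psi$, $H\psi$, and $H^2\psi$ have norm $O(1)$; the vectors $U\psi$, $V\psi$, and $HU\psi$ have norm $O(\mu_\pi)$; and $\|U^2\psi\|\ll\mu_\pi^2$. Balls in $X$ refer to a fixed left-invariant Riemannian metric on $G$.

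\begin{lemma}\label{thin}
Let $\psi\in\pi$ be balanced, with $\mu=\mu_\pi$ large. Let $0<\rho\le\mu^{-3/4}$, and suppose that $E$ meets every ball of radius $\rho$ in measure at most $\sigma\rho^3$. Then
$$\|\psi\one_E\|^2\ll\mu^\epsilon\sigma^{2/3}+\mu^{-3/4}.$$
\end{lemma}

\begin{proof}
Let $W(x)=\rho^{-1}\int_0^\rho\one_E(x\exp(\tau H))\,d\tau$. Since $\|H\psi\|\ll1$,
$$\|\psi\one_E\|^2=\int_X|\psi|^2W+O(\rho).$$
Put $R=\mu^{1/2}$ and $n(y)=\exp(y_2V/\mu)\exp(y_1U/\mu)$, and define $\psi_x(y)=\psi(xn(y))$ and $W_x(y)=W(xn(y))$. The mean of $W_x$ over any square of side $\rho\mu$ in $B_{2R}$ is $O(\sigma)$. Since $\rho\mu\le R^{1/2}$ and $W_x\le1$, the weight $W_x\one_{B_R}$ makes the supremum in Lemma \ref{ciw} $O(\sigma^{2/3}R)$.

With $r=y_1/\mu$, differentiation gives
$$\partial_2\partial_1\psi_x(y)=\mu^{-2}\big((V-2rH-r^2U)U\psi\big)(xn(y)),$$
and $VU=-\omega_\pi-H^2-H$. Let $s=\omega_\pi/\mu^2=\pm1$. For $y\in B_{2R}$, the function $(\partial_1\partial_2+s)\psi_x(y)$ is therefore $O(R^{-2})$ in $L^2(X)$, while $\psi_x(y)$ and $\nabla\psi_x(y)$ are $O(1)$. Let $f_x(y)=\chi_1(y/R)\psi_x(y)$, where $\chi_1\in C_c^\infty(B_2)$ equals $1$ on $B_1$. By Plancherel's theorem,
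\begin{equation}\label{quasi}
\int_X\int_{\R^2}\big(1+R|\xi_1\xi_2-s|\big)^2|\hat f_x(\xi)|^2\,d\xi\,dx\ll R^2.
\end{equation}
The part of $f_x$ with frequencies $|\xi_1\xi_2-s|>\frac12$ thus has norm $O(1)$ in $L^2(X\times\R^2)$. So does the part with $|\xi_1|\notin[\frac14,9]$, because the $y_1$-spectrum of $\psi_x$ lies in the support of $b$.

The remaining part is an integral, over $|c-s|\le\frac12$, of Fourier transforms of densities on the arcs $\xi_1\xi_2=c$, $\frac14\le|\xi_1|\le9$. After a bounded rescaling of $y_2$, Lemma \ref{ciw} applies to these arcs uniformly in $c$. We use Minkowski's inequality in $c$, and then the Cauchy--Schwarz inequality with $\int(1+R|c-s|)^{-2}dc\ll1/R$. By \eqref{quasi}, the result is
$$\int_X\int_{B_R}|\psi_x|^2W_x\,dy\,dx\ll R^{2+\epsilon}\sigma^{2/3}+1.$$
The left-hand side is the area of $B_R$ times $\int_X|\psi|^2W$, and the lemma follows.
\end{proof}

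\begin{lemma}\label{four}
Let $0<\delta\le1$, and let $z_1,\dots,z_4$ be unit vectors in the plane. Suppose that, for every unit vector $e$,
$$|e\cdot(z_1+z_2+z_3+z_4)|\le\delta^2+\delta\max_j|e\wedge z_j|.$$
Then the four vectors can be divided into two pairs, each with sum $O(\delta)$.
\end{lemma}

\begin{proof}
The sum $s$ of the four vectors satisfies $|s|\le2\delta$. Relabel the first three so that $d_1=|z_1+z_2|$, $d_2=|z_1+z_3|$, and $d_3=|z_2+z_3|$ are in increasing order. Since $d_1^2+d_2^2+d_3^2\ge3$, we have $d_3\ge1$. Each $z_j$ lies within $O(d_2+\delta)$ of $z_4$ or $-z_4$. Viewing the vectors as complex numbers, we have
$$(z_1+z_2)(z_1+z_3)(z_2+z_3)=z_1z_2z_3\big(|s-z_4|^2-1\big).$$
The hypothesis with $e=z_4$ now gives $d_1d_2\le|s|^2+2|s\cdot z_4|\ll\delta(d_2+\delta)$. Hence $d_1\ll\delta$, and so also $|z_3+z_4|\ll\delta$.
\end{proof}

\section{Proof of Theorem \ref{spread}}

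The embedding $H^1(X)\subset L^6(X)$ gives $\|g\one_E\|\ll\Lambda|E|^{1/3}$, which proves the theorem for $\eta\ge4$. It therefore suffices to assume the theorem for $\eta'=\frac{11}{10}\eta$ and deduce it for $\eta$. We may suppose that $\Lambda$ is large. Put $\Lambda'=\Lambda^{7/8}$, so that $\Lambda'^{-\eta'}=\Lambda^{-77\eta/80}$. Below, $E$ is any set of measure at most $\Lambda^{-\eta}$, and $\kappa_1,\kappa_2$ are positive constants that do not depend on $\Lambda$, $E$, or $\pi$.

We first prove that
\begin{equation}\label{bal}
\|\psi\one_E\|\ll\Lambda^{-\kappa_1}\qquad\text{if $\psi\in\pi$ is balanced and }\mu_\pi\le\Lambda^{7/6}.
\end{equation}
If $\mu_\pi\le\Lambda'$, then a fixed multiple of $|\psi|$ lies in $\mathcal{G}(\Lambda')$, and \eqref{bal} follows from our assumption. Otherwise, set $\rho=1/\Lambda'\le\mu_\pi^{-3/4}$ and $\sigma=\Lambda^{-\eta/32}$. Let $E_1$ be the set of $x\in E$ for which the ball of radius $2\rho$ about $x$ meets $E$ in measure at most $\sigma\rho^3$. Lemma \ref{thin} applies to $E_1$ and bounds $\|\psi\one_{E_1}\|$ by a negative power of $\Lambda$.

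Let $E^*$ be the $\rho$-neighborhood of $E\setminus E_1$. The ball of radius $3\rho$ about any point of $E^*$ meets $E$ in measure greater than $\sigma\rho^3$. By Fubini's theorem, $|E^*|\ll\Lambda^{-31\eta/32}$, so that $|E^*|\le\Lambda'^{-\eta'}$ for large $\Lambda$. Let $w_\rho\geq 0$ be a standard smooth bump on the ball of radius $\rho$ about the identity of $G$, with $\int w_\rho^2=1$. Define
$$g_0(x)=\Big(\int_G|\psi(xh)|^2w_\rho(h)^2\,dh\Big)^{1/2}.$$
Then $\|\psi\one_{E\setminus E_1}\|\le\|g_0\one_{E^*}\|$, and $g_0$ is subinvariant by Minkowski's inequality. Moving a derivative onto $w_\rho$ shows that $\|Ug_0\|,\|Vg_0\|\ll1/\rho$. For $a=\exp(\tau H)$ we have
$$g_0(xa)^2=\int_G|\psi(xha)|^2w_\rho(a^{-1}ha)^2\,dh.$$
The vector field that generates this conjugation has size $O(\rho)$ on the support of $w_\rho$. Hence $\|Hg_0\|\ll\|H\psi\|+\|\psi\|\ll1$. A fixed multiple of $g_0$ thus lies in $\mathcal{G}(\Lambda')$, and our assumption completes the proof of \eqref{bal}.

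Now let $g\in\mathcal{G}(\Lambda)$, and let $g_\pi$ be its projection to $\pi$. We claim that
\begin{equation}\label{comp}
\|g_\pi\one_E\|\ll\Lambda^{-\kappa_2}\qquad\text{if }\mu_\pi\le\Lambda^{7/6}.
\end{equation}
The vector $g_\pi$ satisfies the same four norm bounds as $g$. In the Kirillov model, its restriction to $|z|\ge\Lambda^2$ has norm at most $1/\Lambda$. The spectral gap of $X$ gives a $c>0$ such that
$$|(\exp(rU)f,f)|\ll(1+|r|)^{-c}\big(\|f\|+\|\Theta f\|\big)^2$$
for all $f$ of mean zero; see \cite{CHH}. Averaging this against a Fej\'er kernel in $r$ shows that the restriction of $g_\pi$ to $|z|\le\Lambda^{-C}$ also has norm $O(1/\Lambda)$, if $C$ is a large enough constant.

A smooth dyadic partition divides the rest of $g_\pi$ into $O(\log\Lambda)$ pieces. Translating a piece along the geodesic flow replaces $E$ by a set of the same measure. After a suitable translation, the piece corresponds to $b(z/\mu_\pi)$, where $b$ is supported in $1\le|z|\le4$ and is bounded in $H^1(\R)$. Mollifying $b$ at scale $\Lambda^{-\kappa_1/3}$ changes it by $O(\Lambda^{-\kappa_1/3})$ in $L^2$ and gives a function of $C^2$ norm $O(\Lambda^{2\kappa_1/3})$. Thus \eqref{bal} implies \eqref{comp} with $\kappa_2=\kappa_1/4$.

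It remains to use the subinvariance of $g$. Take $\alpha=\min(\eta/4,1/12)$ in Lemma \ref{few}. The operator $A$ has norm $O(\Lambda^\alpha)$, and $0\le g\le Ag$, so
$$\|g\one_E\|\le\|\one_EAg\|.$$
Put $\tau=\Lambda^{-\kappa_2/(4k)}$, and divide the spectral expansion of $g$ into four parts. The constant term contributes $O(\Lambda^{\alpha-\eta/2})$. Since
$$|\omega_\pi|\,\|g_\pi\|^2\le\|Hg_\pi\|^2+\|Ug_\pi\|\,\|Vg_\pi\|,$$
the terms with $\mu_\pi>\Lambda^{7/6}$ contribute $O(\Lambda^{\alpha-1/6})$. Among the other terms, those with $|a_\pi|\le\tau$ contribute at most $\tau$, by orthogonality. By \eqref{comp} and Lemma \ref{few}, those with $|a_\pi|>\tau$ contribute
$$\ll\Lambda^{-\kappa_2}\tau^{1-2k}\sum_{\mu_\pi\le\Lambda^{7/6}}|a_\pi|^{2k}\ll\Lambda^{-\kappa_2/2+\epsilon}.$$
All four bounds are negative powers of $\Lambda$. This proves Theorem \ref{spread}.

\section{Proof of Theorem \ref{split}}

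Consider the vectors $M^{-1/2}\sum c(m/M)\varphi_m$, where $c$ ranges over a bounded subset of $C_c^\infty(\R)$. By \eqref{ladder}, the operator $H-it$ replaces the coefficient $c_m=c(m/M)$ by
$$\frac{it}2(c_{m+1}-2c_m+c_{m-1})-\frac14(c_{m+1}+c_{m-1})-\frac m2(c_{m+1}-c_{m-1}).$$
As $t=M^2$, it maps such a family of vectors to another one. The same is true of $H_{\pi/2}/M$ and $\Theta/M$, and hence of $U/M$ and $V/M$. In particular, a fixed multiple of $|\Psi|$ lies in $\mathcal{G}(M)$. The set $E=\{|\Psi|>t^\eta\}$ has measure $O(t^{-2\eta})$. Theorem \ref{spread} therefore gives
$$\|\Psi\one_E\|\ll1/L,\qquad L=t^{\kappa_0},$$
for some fixed $0<\kappa_0\le\eta$.

Fix $W\in C_c^\infty(\R^3)$ with integral one, and set
$$Pf(x)=L^3M^2\iiint f\big(x\exp(sV)\exp(rU)\exp(\tau H)\big)e^{-it\tau}W(LMs,LMr,L\tau)\,ds\,dr\,d\tau.$$
The bounds for the first derivatives of $\Psi$ show that $\|P\Psi-\Psi\|\ll1/L$. In the coordinates $(s,r,\tau)$, the right-invariant vector fields attached to $V$, $H$, and $U$ are
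$$\partial_s,\qquad\partial_\tau+r\partial_r-s\partial_s,\qquad(1+2sr)\partial_r-s^2\partial_s+2s\partial_\tau.$$
Differentiating the kernel of $P$, we see that $\mathcal{D}P$ is bounded on $L^2(X)$ and on $L^\infty(X)$, uniformly in $t$, for each fixed product $\mathcal{D}$ of the operators
$$(H-it)/L,\qquad U/(LM),\qquad V/(LM).$$
Define $\Psi'=P(\Psi\one_{X\setminus E})$ and $\Psi''=\Psi-\Psi'$. For each such $\mathcal{D}$,
\begin{equation}\label{adapted}
\|\mathcal{D}\Psi'\|_\infty\ll t^\eta,\qquad\|\mathcal{D}\Psi''\|\ll1,\qquad\|\Psi''\|\ll1/L.
\end{equation}
We take $\beta'_x(\theta)=M^{1/2}\Psi'(xk_\theta)$ and $\beta''_x(\theta)=M^{1/2}\Psi''(xk_\theta)$.

Consider the correlation
$$I=\int_X\beta'_x(\theta_1)\overline{\beta'_x(\theta_2)}\,\overline{\beta'_x(\theta_3)}\beta'_x(\theta_4)\,dx\ll M^2t^{4\eta},$$
and put $(z_1,z_2,z_3,z_4)=(e_{\theta_1},-e_{\theta_2},-e_{\theta_3},e_{\theta_4})$. Applying $H_\phi-it\cos(\phi-\theta)$ to a function $f(xk_\theta)$ amounts to applying
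$$\cos(\phi-\theta)(H-it)-\tfrac12\sin(\phi-\theta)(U+V)$$
to $f$. The integral over $X$ of a derivative along $H_\phi$ vanishes. By Leibniz's rule and \eqref{adapted}, for every $n$ and $\phi$,
$$\big(t\,|e_\phi\cdot(z_1+z_2+z_3+z_4)|\big)^n\,|I|\ll_nM^2t^{4\eta}\Big(L+LM\max_j|e_\phi\wedge z_j|\Big)^n.$$
Let $\delta=L^{3/2}/M$. If the hypothesis of Lemma \ref{four} fails, then a large choice of $n$ gives $I\ll t^{-100}$. Otherwise, modulo $2\pi$ and up to errors $O(\delta)$,
$$(\theta_2,\theta_4)=(\theta_1,\theta_3),\qquad\text{or}\quad(\theta_3,\theta_4)=(\theta_1,\theta_2),\qquad\text{or}\quad(\theta_3,\theta_4)=(\theta_2+\pi,\theta_1+\pi).$$
The left-hand side of \eqref{light} is the integral of $I\,q(\theta_1,\theta_2)\overline{q(\theta_3,\theta_4)}$. Note that $M^2t^{4\eta}\delta^2\le t^{7\eta}$ and $\delta=o(t^{-1/3})$. The first of the three regions contributes the second term on the right of \eqref{light}. By the Cauchy--Schwarz inequality, the other two regions and the negligible part contribute the first term. This proves \eqref{light}.

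The same integration by parts with two factors shows that $\int_X\beta''_x(\theta_1)\overline{\beta''_x(\theta_2)}\,dx$ is $O(t^{-100})$ unless $|e_{\theta_1}-e_{\theta_2}|\le2\delta$. By \eqref{adapted}, it is always $O(M/L^2)$. Schur's test bounds the left-hand side of \eqref{heavy} by a constant times
$$\frac{M\delta}{L^2}\int|b|^2=L^{-1/2}\int|b|^2.$$
This proves Theorem \ref{split} with $\kappa=\kappa_0/2$.

\section{Proof of Theorem \ref{ridge}}\label{sec:ridge}

The function $u$ is real analytic. It satisfies $\Delta_{\mathbf{g}}u+\ell u=0$, where $\ell=1+1/(4t^2)$ and $\mathbf{g}$ is the metric of curvature $-t^{-2}$ in normal coordinates. On $B_{4K}$ we have $\mathbf{g}_{ij}=\delta_{ij}+O(K^2/t^2)$.

We begin by describing the set $\mathcal{C}$ of non-strict local extrema. By the strong maximum principle, $u$ does not vanish at a local extremum. At a critical point where $u\ne0$, the Hessian has non-zero trace. In suitable analytic coordinates near such a point,
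$$u=c\pm y_1^2+k(y_2),\qquad k(0)=k'(0)=0,$$
with $k$ analytic. Either the critical point is isolated, or $k\equiv0$ and the nearby critical points form a smooth curve of non-strict extrema. An analytic function takes finitely many values on its critical points in a compact set, so $u\neq 0$ at every limit point of $\mathcal{C}$. It follows that $\mathcal{C}$ is a closed one-dimensional submanifold of $B_{4K}$.

No component of $\mathcal{C}$ is compact. Otherwise we could choose an innermost closed curve in $\mathcal{C}$. The function $u$ is constant on this curve but not inside it, so it has an extremum inside. That extremum does not lie on $\mathcal{C}$, and is therefore strict, contrary to hypothesis.

Next we derive a conservation law. Let $h(y)=t\sinh(|y|/t)\,y/|y|$. This map does not decrease Euclidean distances, and $Dh=I+O(K^2/t^2)$ on $B_{4K}$. Its components $h_1,h_2$ are coordinates of the hyperboloid model, so the Hessian of $h_j$ is $t^{-2}h_j\mathbf{g}$. Using the metric $\mathbf{g}$, define
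$$\alpha_j=\big(u^2+\ell^{-1}|du|^2\big)\,dh_j-2\ell^{-1}(du\cdot dh_j)\,du.$$
If $\mathcal{H}$ denotes the Hessian of $u$, acting on covectors, then
\begin{align*}
d\alpha_j&=2u\,du\wedge dh_j+2\ell^{-1}\big(\mathcal{H}du\wedge dh_j+du\wedge\mathcal{H}dh_j\big)\\
&=2\big(u+\ell^{-1}\Delta_{\mathbf{g}}u\big)\,du\wedge dh_j=0.
\end{align*}
Let $\widetilde\Phi:B_{4K}\to\R^2$ satisfy $d\widetilde\Phi=(\alpha_1,\alpha_2)$ and $\widetilde\Phi(0)=0$. Integration along rays gives
\begin{equation}\label{compare}
|\widetilde\Phi-\Phi_u|\ll K^3t^{-2}\|u\|^2_{C^1(B_{4K})}.
\end{equation}
Moreover,
\begin{equation}\label{flux}
d\widetilde\Phi=u^2\,dh+O\big(|\nabla u|^2|dy|\big).
\end{equation}

We now integrate \eqref{flux} along an ascending path. We may assume that $u(p)>0$. Let $\sigma>0$ be small; the notation $O_u$ allows dependence on $u$ and $K$, but not on $\sigma$. Starting from $p_0=p$, let $p_{j+1}$ maximize $u$ on the closed disc of radius $\sigma$ about $p_j$. Stop as soon as $|h(p_j)-h(p)|\ge K$ or $p_j$ is a local maximum.

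Every step except possibly the last has length $\sigma$ and strictly increases $u$. Apart from the last point, the $p_j$ are therefore $\sigma$-separated, and the process stops after $O_u(\sigma^{-2})$ steps. If it stops with $|h(p_j)-h(p)|<K$, then $p_j\in\mathcal{C}$. In that case we add one more step, following $\mathcal{C}$ until $|h-h(p)|=K$. This is possible because no component of $\mathcal{C}$ is compact. Call the final point $p_n$. Then $|p_n-p|\le K+\sigma$.

Write $u_j=u(p_j)$ and $G_j=|\nabla u(p_j)|$. By \eqref{flux} and Taylor's theorem,
$$\widetilde\Phi(p_{j+1})-\widetilde\Phi(p_j)=u_j^2\big(h(p_{j+1})-h(p_j)\big)+O(\sigma G_j^2)+O_u(\sigma^3).$$
There is no error for a step along $\mathcal{C}$. The choice of $p_{j+1}$ gives $u_{j+1}-u_j\ge\sigma G_j-O_u(\sigma^2)$, and hence
$$\sigma G_j^2\le2G_j(u_{j+1}-u_j)+O_u(\sigma^3).$$
The sum of the errors is thus $O(\|u\|^2_{C^1(p+B_K)})+O_u(\sigma)$. By partial summation, the sum of the main terms is
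$$u_{n-1}^2\big(h(p_n)-h(p)\big)-\sum_{j=1}^{n-1}(u_j^2-u_{j-1}^2)\big(h(p_j)-h(p)\big).$$
The sequence $u_j^2$ is non-decreasing, and $|h(p_j)-h(p)|<K\le|h(p_n)-h(p)|$ for $j<n$. This vector therefore has length at least $Ku(p)^2$, and so
$$Ku(p)^2\le|\widetilde\Phi(p_n)-\widetilde\Phi(p)|+O\big(\|u\|^2_{C^1(p+B_K)}\big)+O_u(\sigma).$$
Let $\sigma\to0$ along a sequence for which $p_n$ converges to a point $p'$, and apply \eqref{compare}. This proves Theorem \ref{ridge}.

\end{document}
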